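\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[ruled]{algorithm2e}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\F}{{\rm F}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\title{Spectral Clustering in Sparse Stochastic Block Models\\ down to the Critical Scale $n^{-1/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In stochastic block models of bounded average degree $d$, non-backtracking spectral methods are known to succeed at any fixed distance above the Kesten--Stigum threshold. We prove that they succeed at every distance $\eps\gg n^{-1/3}$, the scale of the corresponding transition for Gaussian matrices. For two communities with signal-to-noise ratio $1+\eps$, a parameter-free spectral estimator has squared correlation $(1+o(1))\eps/(1+\eps)$ with the truth, and no estimator exceeds $2\eps+O((\log n/n)^{1/3})$. For any bounded number of communities with equal expected degrees, we locate all real non-backtracking eigenvalues beyond $\sqrt d+O_\p(n^{-1/3})$ and find the overlaps of their eigenvectors. Earlier bounds had logarithmic precision, even for Erd\H{o}s--R\'enyi graphs. The proof inserts the edges one at a time and follows the inverse of the Bethe Hessian through a closed system of four statistics.
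\end{abstract}

\section{Introduction}

Spectral clustering estimates the communities of a network from a few eigenvectors, and its accuracy is usually studied under the stochastic block model (SBM) \cite{abbe}. Suppose two nodes are joined with probability $p$ within a community and $q$ across communities. When $n(p-q)^2/p\to\infty$, Zhang \cite{zhang} determined the exact error exponent of spectral clustering on the trimmed adjacency matrix, allowing degrees far below $\log n$. See \cite{zhou} for recent progress in that regime.

When the degrees are bounded, there is a phase transition. For two equal communities write
\begin{equation}\label{eq:snr}
\frac{n(p-q)^2}{2(p+q)}=1+\eps .
\end{equation}
For fixed parameters, the communities can be estimated better than by chance exactly when $\eps>0$ \cite{dkmz,massoulie,mns15,mns18}. This is the Kesten--Stigum threshold. It is attained by the non-backtracking matrix \cite{redemption,blm} and by its symmetric counterpart, the Bethe Hessian \cite{skz,sz,dm1,dm2}. These results say little about how large the network has to be: \emph{How close to the threshold does spectral clustering work on $n$ nodes? Could another method do much better there?}

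For dense spiked random matrices, the first question has a classical answer. The outlier and its eigenvector follow their limiting formulas as soon as $\eps\gg n^{-1/3}$, and this scale is sharp \cite{bbp,bv,ky}. For SBMs of bounded degree, the known arguments count paths in blocks of length $O(\log n)$. To our knowledge, they resolve the threshold only up to an inverse power of $\log n$. This leaves open whether an efficient method works at $\eps=n^{-c}$ for any $c>0$.

We show that a standard spectral method works all the way down to $n^{-1/3}$. Let $\hat x$ be the unit vector returned by Algorithm \ref{alg} below. It is computed in polynomial time without knowledge of $p$ or $q$.

\begin{theorem}\label{thm:intro}
Let $n$ be even and let $\sigma\in\{\pm1\}^n$ be a uniformly random partition into two equal communities. Assume $L^{-1}\le np,nq\le L$ for a constant $L\ge 2$, and define $\eps=\eps_n$ by \eqref{eq:snr}.
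\begin{enumerate}[(i)]
\item If $n^{1/3}\eps\to\infty$, then
\[
\frac1n\langle \hat x,\sigma\rangle^2=(1+o_\p(1))\,\frac{\eps}{1+\eps}.
\]
\item There is $C=C(L)$ such that, for any value of $\eps$, every estimator $\tilde x$ of unit norm satisfies
\[
\frac1n\E\langle \tilde x,\sigma\rangle^2\le 2\max\{\eps,0\}+C\Big(\frac{\log n}{n}\Big)^{1/3}.
\]
\end{enumerate}
\end{theorem}

Thus for $(\log n/n)^{1/3}\ll\eps\ll1$, the spectral estimator is within a factor $2+o(1)$ of the best estimator, efficient or not. For smaller $\eps$, no estimator has expected squared correlation above the order $(\log n/n)^{1/3}$. For fixed $\eps$, part (i) is the known overlap of the non-backtracking eigenvector \cite{blm,sm}. What is new is that $\eps$ may vanish polynomially.

Part (i) comes from a theorem on general SBMs, Theorem \ref{thm:spectrum}, which is already new without communities. In the Erd\H{o}s--R\'enyi graph $G(n,d/n)$ with $d>1$ fixed, it shows that every real non-backtracking eigenvalue is either $d+o_\p(n^{-1/3})$ or of modulus at most $\sqrt d+O_\p(n^{-1/3})$.

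The closest earlier work is that of Bordenave, Lelarge and Massouli\'e \cite{blm}. They bound all uninformative eigenvalues, real or complex, by $\sqrt d+o(1)$; see also \cite{sm}. Stephan and Zhu \cite{sz} count the negative eigenvalues of the Bethe Hessian at parameter $\sqrt d+(\log n)^{-a}$, for $a<1$ and $d\ge2$. Dong and McKenzie \cite{dm1,dm2} treat every fixed $d>1$ and prove that its eigenvectors achieve weak recovery. Polynomial precision at bounded degree is known for random \emph{regular} graphs. There, Huang, McKenzie and Yau \cite{hmy1,hmy2} showed that the extreme nontrivial adjacency eigenvalues fluctuate on the scale $n^{-2/3}$. For degree $d+1$, the map $r\mapsto r+d/r$ turns this into the scale $n^{-1/3}$ for real non-backtracking eigenvalues. Theorem \ref{thm:spectrum} gives an upper bound on this scale for graphs with Poisson degrees.

Our proof does not count paths. The normalized Bethe Hessian is the identity plus one matrix of rank two for each edge, and on a forest its inverse has unit diagonal whatever the degrees are. We insert the edges in random order and follow the inverse. After centering it is nearly a martingale, and four statistics of it obey a closed system of inequalities as long as $n\eps^3$ is large. Eigenvectors need no separate analysis. We restart the process from spiked initial matrices and recover them from a trace.

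Following a resolvent through low-rank updates goes back to the barrier method \cite{bss,sv}. Following it along a flow that keeps its diagonal constant is the method of characteristics for Dyson Brownian motion \cite{vsw,ah}. Part (ii) adapts information percolation \cite{ekps,pw,ab} and uses revealed labels as in \cite{montanari}.

The contributions are as follows.
\begin{enumerate}
\item We give a polynomial-time guarantee for community detection at bounded degree within a polynomially small distance of the threshold, reaching the scale $n^{-1/3}$.
\item We locate the real non-backtracking eigenvalues of sparse SBMs and Erd\H{o}s--R\'enyi graphs on that scale, with no logarithmic loss.
\item We obtain these results from a short resolvent argument that needs neither degree trimming nor the removal of short cycles.
\end{enumerate}
We do not treat non-real eigenvalues, and we do not prove that uninformative real eigenvalues reach $\sqrt d+cn^{-1/3}$. Accuracy is measured by correlation, and we do not analyze the rounding of $\hat x$ to labels.

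\paragraph{Organization.} Section \ref{sec:pre} introduces the model and the algorithm and explains the exponent $1/3$. Section \ref{sec:main} states the main results. Section \ref{sec:proofs} proves the spectral results. The lower bound is proved in Appendix \ref{app:lower}, and two auxiliary lemmas in Appendix \ref{app:aux}.

\paragraph{Notation.} For a matrix $X$, we write $\|X\|$, $\|X\|_\F$ and $\|X\|_m$ for the operator, Frobenius and Schatten $m$-norms. The vector of diagonal entries is $\diag X$, and $X\circ X$ is the entrywise square. Vector norms are Euclidean. The constants $C$, and those implicit in $O(\cdot)$ and $\lesssim$, depend only on $L$.

\section{Preliminaries}\label{sec:pre}

\subsection{Stochastic Block Models}

Fix labels $z^*\in[k]^n$, with community sizes $n_1,\dots,n_k$. Let $P$ be a symmetric $n\times n$ matrix whose entry $P_{ij}$ depends only on $(z_i^*,z_j^*)$. The adjacency matrix $A$ is symmetric with zero diagonal, and the entries $A_{ij}\sim\text{Bernoulli}(P_{ij})$, $i<j$, are independent. All parameters may depend on $n$, subject to
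\begin{equation}\label{eq:assume}
0\le P_{ij}\le L/n,\qquad \min_b n_b\ge n/L,\qquad P\mathbf 1=d\mathbf 1,\qquad d\ge 1+1/L .
\end{equation}
The third condition is the usual requirement that degrees do not reveal the labels.

Let $\V$ be the space of vectors that are constant on communities, and $\Pi$ the orthogonal projection onto it. Then $P=\Pi P\Pi$. Denote the eigenvalues of $P$ on $\V$ by $d=\mu_1\ge\dots\ge\mu_k$. Let $I_b$ be the diagonal projection onto community $b$. For $\phi\in\mathbb R^n$, let $\bar\phi_b$ be its average over that community. By \eqref{eq:assume},
\begin{equation}\label{eq:convex}
\text{each $(P\phi)_i$ is $d$ times a convex combination of $\bar\phi_1,\dots,\bar\phi_k$.}
\end{equation}

\subsection{Spectral Clustering}

Let $D$ be the diagonal matrix of degrees. The Bethe Hessian \cite{skz} is
\[
H(r):=(r^2-1)I-rA+D .
\]
By the Ihara--Bass formula \cite{bass}, the zeros of $\det H$ other than $\pm1$ are exactly the eigenvalues of the non-backtracking matrix other than $\pm 1$. We work only with $H$.

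\begin{algorithm}[ht]
\KwIn{Adjacency matrix $A$}
\KwOut{Unit vector $\hat x\in\mathbb R^n$}
\nl Compute the average degree $\bar d$ and the real zeros of $\det H$.\\
\nl Discard the zeros within $n^{-1/3}$ of $\bar d$. Let $\hat r$ be a remaining zero of largest modulus.\\
\nl Return a unit vector $\hat x$ with $H(\hat r)\hat x=0$, or any unit vector if no zero remains.
\caption{Non-backtracking spectral estimator for two communities\label{alg}}
\end{algorithm}

This is the method of \cite{redemption}, restricted to real eigenvalues. The algorithm is not new. Since $\det H$ is an integer polynomial of degree $2n$, its real zeros can be isolated in polynomial time.

We use the parameter $t=1/r$. For $0<dt^2<1$, define the normalized and centered matrix
\begin{equation}\label{eq:K}
K(t):=\frac{H(1/t)}{t^{-2}-1}+tP=I+\sum_{i<j}A_{ij}M_{ij}+tP,
\end{equation}
where, with $e_i$ the standard basis vectors,
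\[
M_{ij}:=\frac{t^2(e_ie_i^T+e_je_j^T)-t(e_ie_j^T+e_je_i^T)}{1-t^2}.
\]
The distance to the threshold is measured by
\begin{equation}\label{eq:uN}
u:=\frac1{1-dt^2},\qquad N:=\frac n{u^3},\qquad \Lambda:=n^{1/3}u .
\end{equation}

\subsection{Tree Analysis and the Exponent $1/3$}

This subsection is heuristic and is not used in the proofs. On a forest, the inverse $G$ of $I+\sum A_{ij}M_{ij}$ has entries $t^{{\rm dist}(i,j)}$. Joining two components by an edge $\{i,j\}$ adds $t(g_ig_j^T+g_jg_i^T)$ to $G$, where $g_i$ is the $i$th column. Let the edges arrive during a unit time interval while $tP$ is added at constant speed. The latter cancels the mean of the increments.

If every edge behaved as in a forest, $u=\|G\|_\F^2/n$ would solve $u'=dt^2u^2$, and $T=\Tr G^3$ would solve $T'=3dt^2uT$. This gives the value of $u$ in \eqref{eq:uN} and $T=\Lambda^3$, so $\|G\|\le\Lambda$. Cycles contribute terms in which a factor $u$ is replaced by $\|G\|^2/n\le\Lambda^2/n=uN^{-1/3}$. These terms are negligible when $N\to\infty$, that is, when $1-dt^2\gg n^{-1/3}$.

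\section{Main Results}\label{sec:main}

\subsection{Eigenvalues and Eigenvectors}

Throughout, $\omega_n$ is any sequence with $\omega_n\to\infty$ and $\omega_n\le n^{1/3}$.

\begin{theorem}\label{thm:spectrum}
Assume \eqref{eq:assume}. There is a sequence $\delta_n\to0$ such that, with probability $1-o(1)$, the following statements hold simultaneously for all real $r$ with $|r|\ge\sqrt d+\omega_nn^{-1/3}$.
\begin{enumerate}[(a)]
\item If $|r-\mu_j|>\delta_nn^{-1/3}$ for all $j$, then $H(r)$ is invertible and has exactly $\#\{j:\mu_j/r>1\}$ negative eigenvalues.
\item Every $\mu_j$ with $|\mu_j|\ge\sqrt d+2\omega_nn^{-1/3}$ is within $\delta_nn^{-1/3}$ of a real zero of $\det H$.
\item If $H(r)x=0$ and $\|x\|=1$, then
\[
\Big|\frac{\|\Pi x\|^2}{1-d/r^2}-1\Big|\le\delta_n,\qquad \|(P-rI)\Pi x\|\le\delta_nn^{-1/3}\|\Pi x\| .
\]
\end{enumerate}
\end{theorem}

Part (a) excludes spurious real eigenvalues. Since it is uniform in $r$, the parameter may be chosen from the data, for example $r=\pm(\sqrt{\bar d}+2\omega_nn^{-1/3})$. The negative eigenvalues of $H(r)$ then count the informative directions up to a window of width $O(\omega_nn^{-1/3})$. Part (c) says that the community component of an eigenvector carries a fraction $1-d/r^2$ of its mass and is an approximate eigenvector of $P$. Taking $k=1$ gives the following consequence.

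\begin{corollary}
Fix $d>1$. In $G(n,d/n)$, with probability $1-o(1)$, every real eigenvalue $r$ of the non-backtracking matrix satisfies $|r-d|\le n^{-1/3}$ or $|r|\le\sqrt d+\omega_nn^{-1/3}$.
\end{corollary}

\subsection{Resolvent Analysis}

Theorem \ref{thm:spectrum} follows by finite-rank perturbation from the next result.

\begin{theorem}\label{thm:resolvent}
Assume \eqref{eq:assume}. With probability $1-o(1)$, for all real $t$ with $\sqrt d+\omega_nn^{-1/3}\le1/|t|\le n$ and all unit vectors $w\in\V$,
\begin{equation}\label{eq:res}
K(t)\succeq\frac{I}{C\Lambda},\qquad |w^TK(t)^{-1}w-1|\le Cn^{-1/3}N^{-1/24},\qquad \Big|\frac{\|K(t)^{-1}w\|^2}{u}-1\Big|\le CN^{-1/48}.
\end{equation}
\end{theorem}

Here $N\gtrsim\omega_n^3$. The powers of $N$ are not optimized. The proof has three steps. We first compute $\Tr(K(t)-cww^T)^{-3}$ for one $t$ and for $c$ as large as about $1-n^{-1/3}$. Comparing several values of $c$ then determines both quadratic forms in \eqref{eq:res}. Finally, an interpolation identity, in which $A$ and $D$ cancel exactly, passes from a coarse grid to all $t$.

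\subsection{Lower Bound}

\begin{theorem}\label{thm:lower}
In the setting of Theorem \ref{thm:intro}, every possibly randomized function $\tilde x$ of $A$ with $\|\tilde x\|=1$ satisfies
\[
n^{-1}\E\langle\tilde x,\sigma\rangle^2\le2\max\{\eps,0\}+C(\log n/n)^{1/3}.
\]
\end{theorem}

This is part (ii) of Theorem \ref{thm:intro}. Applied to one potential edge at a time, information percolation misses the threshold by a constant factor \cite{pw}, because an edge is an asymmetric observation of the labels. We apply it to two revealed nodes with opposite labels at once. Together they give a symmetric observation of every other node, and the resulting exploration is critical at $\eps=0$.

\section{Proofs of Theorem \ref{thm:spectrum} and Theorem \ref{thm:resolvent}}\label{sec:proofs}

We begin with the objects used in the proofs and their basic properties.

\medskip\noindent\emph{Poisson arrivals.} Give each pair $i<j$ an independent Poisson process of rate $P_{ij}$ on $[0,1]$, and let $A_{ij}$ be its number of points. A simple graph with at most $Ln$ edges is at most $e^{L^2}$ times as likely under the SBM as under this model. Indeed, each present edge contributes a factor $e^{P_{ij}}\le e^{L/n}$ to the ratio, and each absent edge a factor at most one. The SBM has at most $Ln$ edges with probability $1-o(1)$. It therefore suffices to prove Theorem \ref{thm:resolvent} in the Poisson model, where the main estimate is the following.

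\begin{proposition}\label{prop:trace}
Let $0<dt^2<1$, let $w\in\V$ be a unit vector, and let $0\le\lambda\le n^{1/3}$. With probability at least $1-CN^{-1/4}$, the matrix $K^\lambda:=K(t)-\frac{\lambda}{1+\lambda}ww^T$ is positive definite and
\[
\Big|\frac{\Tr (K^\lambda)^{-3}}{nu^3}-1-\frac{\lambda^3}n\Big|\le CN^{-1/24}.
\]
\end{proposition}

By enlarging $C$, we may assume that $N$ exceeds any given constant depending on $L$.

\medskip\noindent\emph{Time-dependent scales.} Until the end of Section \ref{sec:trace}, $t$ is fixed and $u,N,\Lambda$ are functions of the time $s\in[0,1]$:
\[
u_s=(1-sdt^2)^{-1},\qquad N_s=n/u_s^3,\qquad \Lambda_s=n^{1/3}u_s .
\]
At $s=1$ they agree with \eqref{eq:uN}. We use repeatedly that
\begin{equation}\label{eq:scales}
u'=dt^2u^2,\qquad \Lambda=N^{1/3}u^2,\qquad \Lambda^3=nu^3,\qquad \Lambda^2/n=uN^{-1/3}.
\end{equation}
Also, for each fixed $m>0$,
\begin{equation}\label{eq:int}
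\int_0^su_r^{m+1}\,dr\lesssim u_s^m .
\end{equation}
This follows from $u'=dt^2u^2$ when $dt^2\ge1/2$, and from $u\le2$ otherwise.

\medskip\noindent\emph{Regular states.} For a positive definite matrix $G$, put
\[
g_i=Ge_i,\qquad a_i=G_{ii}-1,\qquad \rho_i=\|g_i\|^2,\qquad S=\|a\|^2,\qquad T=\Tr G^3 .
\]
Call $G$ \emph{regular} at time $s$ if
\begin{equation}\label{eq:regular}
\max_b|\bar a_b|\le u^{-1}N^{-1/2},\qquad \max_b|\bar\rho_b-u|\le uN^{-1/4},\qquad T\le4\Lambda^3,\qquad S\le u^2N^{1/4}.
\end{equation}

\medskip\noindent\emph{Admissible pairs.} Put $\kappa=1/(L+1)$, so that $t^2\le1/d\le1-\kappa$. Fix $\eta\in(0,1/4)$, depending only on $L$, so small that
\begin{equation}\label{eq:eta}
1-\sqrt{1-\kappa}\,(1+\eta)\ge\sqrt{2\eta},\qquad \frac{2(1-\kappa)(1+\eta)(1+3\eta)}{(1-3\eta)^2}\le2-\kappa .
\end{equation}
Let $\Ex=\{i:|a_i|>\eta\}$. A pair $(i,j)$ is \emph{admissible} if $i\ne j$ and
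\begin{enumerate}[({A}1)]
\item $|a_ia_j|\le\eta$;
\item either $|G_{ij}|\le\eta$, or neither $i$ nor $j$ belongs to $\Ex$;
\item each of $\sqrt{\rho_i\rho_j}$, $|a_j|\rho_i$ and $|a_i|\rho_j$ is at most $\Lambda$.
\end{enumerate}
Since $G_{ij}^2\le G_{ii}G_{jj}$, an admissible pair has $|G_{ij}|\le1+\eta$. Hence
\[
\mathsf d_{ij}:=(1-tG_{ij})^2-t^2a_ia_j\ge\eta .
\]
By Lemma \ref{lem:update}, $G^{-1}+M_{ij}$ is then positive definite, with inverse $G+\Delta_{ij}$, where
\begin{equation}\label{eq:jump}
\Delta_{ij}=\alpha_{ij}(g_ig_j^T+g_jg_i^T)+\gamma_{ij}(a_jg_ig_i^T+a_ig_jg_j^T),\qquad
\alpha_{ij}=\frac{t(1-tG_{ij})}{\mathsf d_{ij}},\quad\gamma_{ij}=\frac{t^2}{\mathsf d_{ij}} .
\end{equation}
For all other pairs, including $i=j$, set $\alpha_{ij}=\gamma_{ij}=0$ and $\Delta_{ij}=0$. The deviation from the forest case is measured by
\[
\zeta_{ij}:=|\alpha_{ij}-t|+|\gamma_{ij}-t^2|\lesssim1 .
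\]

\begin{lemma}\label{lem:static}
If $G$ is regular, then:
\begin{enumerate}[(a)]
\item $\|G\|_m\lesssim\Lambda$ for $3\le m\le\infty$, $\ \|G\|_\F^2\lesssim nu$, $\ S\le\Lambda$, and $\|\rho\|^2\lesssim\Lambda^3$;
\item $\sum_{i\in\Ex}\sum_lG_{il}^4\lesssim\Lambda^2$ and $\|G\circ G\|\lesssim\Lambda$;
\item at most $C\Lambda^2$ pairs with $i\neq j$ are inadmissible, $\ \|\zeta\|_\F^2\lesssim nu$, and $\|\Delta_{ij}\|_\F\lesssim\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first three bounds restate or weaken \eqref{eq:regular}. Positive definiteness gives
\[
\rho_i\le\|G\|G_{ii},\qquad \rho_i^2\le G_{ii}(G^3)_{ii}.
\]
For $i\in\Ex$ we have $G_{ii}\lesssim|a_i|$, so $\sum_{i\in\Ex}(G_{ii}+G_{ii}^2)\lesssim S$. Using the first inequality on $\Ex$ and the second off $\Ex$ gives $\|\rho\|^2\lesssim \Lambda^2S+T\lesssim\Lambda^3$.

(b) For $i\in\Ex$, the sum of $G_{il}^4$ over $l\notin\Ex$ is at most $CG_{ii}\rho_i\lesssim\Lambda G_{ii}^2$. For $l\in\Ex$, use $G_{il}^4\le G_{ii}^2G_{ll}^2$. The total is at most $C(\Lambda S+S^2)\lesssim\Lambda^2$. So the entries of $G\circ G$ with an index in $\Ex$ form a matrix of Frobenius norm $O(\Lambda)$. The remaining symmetric block has row sums at most $\max_{i\notin\Ex}\rho_i\lesssim\Lambda$.

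(c) By Markov's inequality, the numbers of pairs violating (A1), (A2) and (A3) are at most $C$ times
\[
S^2,\qquad \sum_{i\in\Ex}\rho_i\lesssim\Lambda S,\qquad \frac{\|\rho\|^4}{\Lambda^4}+\frac{S\|\rho\|^2}{\Lambda^2},
\]
respectively. Each is $O(\Lambda^2)$. On admissible pairs, $\zeta_{ij}\lesssim|G_{ij}|+|a_ia_j|$. Thus $\|\zeta\|_\F^2\lesssim nu+S^2+\Lambda^2+n\lesssim nu$. The last bound follows from (A3).
\end{proof}

\medskip\noindent\emph{Moments of a jump.} For an array $(\phi_{ij})$, write $\R[\phi]=\frac12\sum_{i,j}P_{ij}\phi_{ij}$. Between arrivals the inverse will move with velocity $-tGPG$. Accordingly, for a symmetric matrix $X$, define
\[
\mathcal D(X):=\R[\Tr X\Delta]-t\Tr(XGPG).
\]

\begin{lemma}\label{lem:moments}
Let $G$ be regular, let $X$ be symmetric, and put $W=GXG$ and $[W]=\|W\|_\F+\sqrt S\,\|\diag W\|$. Then $[W]\lesssim\Lambda^2\|X\|$ and
\begin{align}
\mathcal D(X)&=t^2\sum_i(Pa)_iW_{ii}+O\big(u^{-1}N^{-1/2}[W]\big),\label{eq:m1}\\
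|\mathcal D(X)|&\lesssim u^{-1}N^{-1/2}\Lambda^2\|X\|_3,\qquad \R[(\Tr X\Delta)^2]\lesssim\Lambda^4\|X\|^2/n,\label{eq:m2}\\
\R[\Tr X\Delta^2]&=t^2\sum_i(P\rho)_iW_{ii}+O\big(nu^2N^{-3/8}\|X\|\big),\label{eq:m3}\\
\R[|\Tr\Delta^3|]&\lesssim\Lambda^3uN^{-1/24},\qquad \R[\|\Delta\|_\F^4]\lesssim\Lambda^6/n .\label{eq:m4}
\end{align}
\end{lemma}

\begin{proof}
We have $\|W\|_\F\le\|X\|\|G\|_4^2$ and $|W_{ii}|\le\|X\|\rho_i$. Lemma \ref{lem:static}(a) then gives the bound on $[W]$. By \eqref{eq:jump},
\[
\Tr X\Delta_{ij}=2\alpha_{ij}W_{ij}+\gamma_{ij}(a_jW_{ii}+a_iW_{jj}).
\]
Hence $\R[(\Tr X\Delta)^2]\lesssim[W]^2/n$, and
\[
\mathcal D(X)=\sum_{i,j}P_{ij}(\alpha_{ij}-t)W_{ij}+\sum_{i,j}P_{ij}\gamma_{ij}a_jW_{ii}.
\]
Cauchy--Schwarz and $\|\zeta\|_\F/n\lesssim u^{-1}N^{-1/2}$ give \eqref{eq:m1}. By \eqref{eq:convex} and \eqref{eq:regular}, $|(Pa)_i|\lesssim u^{-1}N^{-1/2}$. Also $\sum_i|W_{ii}|\le\|W\|_1\le\|X\|_3\|G\|_3^2$. This proves \eqref{eq:m2}.

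Let $\Delta^0_{ij}=t(g_ig_j^T+g_jg_i^T)$ and $b_{ij}=|a_j|\rho_i+|a_i|\rho_j$. Then
\[
\|\Delta^0_{ij}\|_\F\lesssim\sqrt{\rho_i\rho_j},\qquad \|\Delta_{ij}-\Delta^0_{ij}\|_\F\lesssim\zeta_{ij}\sqrt{\rho_i\rho_j}+b_{ij}.
\]
Lemma \ref{lem:static} and the bound $S\le u^2N^{1/4}$ give
\[
\R[\rho_i\rho_j]\lesssim nu^2,\qquad
\R[\zeta_{ij}\rho_i\rho_j]\lesssim\frac{\|\zeta\|_\F\|\rho\|^2}n\lesssim nu^2N^{-1/2},\qquad
\R[b_{ij}^2]\lesssim\frac{S\|\rho\|^2}n\lesssim nu^2N^{-3/4}.
\]
By Cauchy--Schwarz, $\R[b_{ij}\sqrt{\rho_i\rho_j}]\lesssim nu^2N^{-3/8}$. Therefore
\begin{equation}\label{eq:compare}
\R\big[\|\Delta-\Delta^0\|_\F(\|\Delta\|_\F+\|\Delta^0\|_\F)\big]\lesssim nu^2N^{-3/8}.
\end{equation}
Direct multiplication gives
\[
\Tr X(\Delta^0_{ij})^2=t^2\big(\rho_jW_{ii}+\rho_iW_{jj}+2(G^2)_{ij}W_{ij}\big).
\]
The last term contributes at most $C\Lambda^4\|X\|/n=Cnu^2N^{-2/3}\|X\|$ to $\R$. Together with \eqref{eq:compare}, this proves \eqref{eq:m3}.

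The eigenvalues of $\Delta^0_{ij}$ on the span of $g_i,g_j$ are $t((G^2)_{ij}\pm\sqrt{\rho_i\rho_j})$. So $|\Tr(\Delta_{ij}^0)^3|\le8|(G^2)_{ij}|\rho_i\rho_j$, which contributes at most $C\Lambda^5/n=C\Lambda^3uN^{-1/3}$. On admissible pairs, both $\Delta$ and $\Delta^0$ have norm $O(\Lambda)$. By \eqref{eq:compare}, replacing $\Delta^0$ by $\Delta$ there costs at most $C\Lambda nu^2N^{-3/8}=C\Lambda^3uN^{-1/24}$. On the other pairs $\Delta=0$. Finally, (A3) gives
\[
\R[\|\Delta\|_\F^4]\lesssim\R[\rho_i^2\rho_j^2+\Lambda^2b_{ij}^2]\lesssim(\|\rho\|^4+\Lambda^2S\|\rho\|^2)/n\lesssim\Lambda^6/n.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:trace}}\label{sec:trace}

Start from $K_0=I-\frac\lambda{1+\lambda}ww^T$. Let $K_s$ move with velocity $tP$, and add $M_{ij}$ whenever an edge arrives at a pair that is admissible just before the arrival. Other arrivals are ignored. Write $G_s=K_s^{-1}$. Since $G_0=I+\lambda ww^T$ and $w_i^2\le L/n$, initially
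\begin{equation}\label{eq:initial}
|\bar a_b|\lesssim n^{-2/3},\qquad |\bar\rho_b-1|\lesssim n^{-1/3},\qquad S\lesssim 1,\qquad \frac T{n}=1+\frac{\lambda^3}n+O(n^{-1/3}).
\end{equation}
In particular, $G_0$ is regular. Let $\tau$ be the infimum of the times at which $G_s$ is not regular, with $\tau=1$ if there is none. We stop the process at $\tau$. It stays positive definite up to and including $\tau$, by the bound on $T$ and Lemma \ref{lem:update}.

By Lemma \ref{lem:static}(c), ignored arrivals occur at rate at most $C\Lambda^2/n=CuN^{-1/3}$. By \eqref{eq:int}, the probability that one occurs by time $\tau$ is $O(N_1^{-1/3})$. If none occurs and $\tau=1$, then $K_1=K^\lambda$.

We now show that each inequality in \eqref{eq:regular} is strict at time $\tau$, outside an event of probability $O(N_1^{-1/4})$. For a smooth function $F$, the process $F(G_s)$ is the integral of its drift
\[
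\R[F(G+\Delta)-F(G)]-t\,\nabla F(G)\cdot GPG
\]
plus a martingale. The predictable variation of the martingale has rate $\R[(F(G+\Delta)-F(G))^2]$. All the estimates below are for the stopped process.

To compare a martingale with a time-dependent threshold, we split $[0,1]$ into intervals on which $u$ at most doubles and apply a maximal inequality on each. The resulting probabilities are negative powers of $N$. They form a geometric series, dominated by the term with $N=N_1$. Finally, \eqref{eq:int} gives $\int_0^s u_rN_r^{-c}dr\lesssim N_1^{-c}\le1$ for fixed $c>0$. Hence, for $m=1,2$,
\begin{equation}\label{eq:gronwall}
\exp\int_r^s(m+N^{-1/4})\,dt^2u\lesssim(u_s/u_r)^m .
\end{equation}

\medskip\noindent\emph{The averages $\bar a_b$.} Take $X=I_b/n_b$. Then $W_{ii}\ge0$ and $\sum_iW_{ii}=\bar\rho_b$. By \eqref{eq:m1} and \eqref{eq:convex}, the drift of $\bar a_b$ is in absolute value at most
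\[
(1+N^{-1/4})\,dt^2u\max_c|\bar a_c|+CN^{-5/6}.
\]
By \eqref{eq:m2}, the variation rate is $O(\Lambda^4/n^3)=O(u^{-1}N^{-5/3})$, which integrates to $O(u^{-2}N^{-5/3})$. By Doob's inequality, outside probability $O(N_1^{-4/15})$ the martingale is at all times at most
\[
u^{-1}N^{-7/10}=n^{-7/10}u^{11/10}.
\]
The term $CN^{-5/6}$ integrates to $O(u^{-1}N^{-5/6})$, which is smaller. Since $11/10>1$, Gr\"onwall's lemma with \eqref{eq:initial} and \eqref{eq:gronwall} gives
\[
\max_b|\bar a_b|\lesssim n^{-2/3}u+n^{-7/10}u^{11/10}\lesssim u^{-1}N^{-2/3}.
\]

\medskip\noindent\emph{The averages $\bar\rho_b=\Tr(I_bG^2)/n_b$.} Apply \eqref{eq:m2} with $X=(I_bG+GI_b)/n_b$. The linear part of the drift is then $O(u^2N^{-1/2})$. Apply \eqref{eq:m3} with $X=I_b/n_b$. The quadratic part is then $dt^2\bar\rho_b\tilde\rho+O(u^2N^{-3/8})$, where $\tilde\rho$ is a convex combination of the $\bar\rho_c$. Since $u'=dt^2u^2$, the drift of $\bar\rho_b-u$ is in absolute value at most
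\[
(2+N^{-1/4})\,dt^2u\max_c|\bar\rho_c-u|+Cu^2N^{-3/8}.
\]
By \eqref{eq:m2} and \eqref{eq:m4}, the variation rate is $O(\Lambda^6/n^3)=O(u^3/N)$, which integrates to $O(u^2/N)$. Outside probability $O(N_1^{-3/10})$, the martingale is at all times at most
\[
uN^{-7/20}=n^{-7/20}u^{41/20}.
\]
The integrated error $O(uN^{-3/8})$ is smaller. Since $41/20>2$, Gr\"onwall's lemma gives
\[
\max_b|\bar\rho_b-u|\lesssim n^{-1/3}u^2+n^{-7/20}u^{41/20}\lesssim uN^{-1/3}.
\]

\medskip\noindent\emph{The trace $T$.} A jump of $T$ equals $3\Tr G^2\Delta+3\Tr G\Delta^2+\Tr\Delta^3$. Use \eqref{eq:m2} with $X=3G^2$, \eqref{eq:m3} with $X=3G$, and \eqref{eq:m4}. By \eqref{eq:convex}, $(P\rho)_i=du(1+O(N^{-1/4}))$. So the drift of $T$ is
\[
3dt^2uT+O(\Lambda^3uN^{-1/24}).
\]
As $(\Lambda^3)'=3dt^2u\Lambda^3$, the ratio $T/\Lambda^3$ has drift $O(uN^{-1/24})$. The last two terms of a jump of $T$ are $O(\Lambda\|\Delta\|_\F^2)$. By \eqref{eq:m2} and \eqref{eq:m4}, the ratio therefore has variation rate $O(\Lambda^2/n)=O(uN^{-1/3})$. By Doob's inequality, outside probability $O(N_1^{-1/4})$,
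\begin{equation}\label{eq:T}
\sup_{s\le\tau}\Big|\frac{T_s}{\Lambda_s^3}-1-\frac{\lambda^3}n\Big|\lesssim N_1^{-1/24}.
\end{equation}
In particular, $T_s<4\Lambda_s^3$.

\medskip\noindent\emph{The sum of squares $S$.} For the linear part of the drift, take $X$ diagonal with entries $2a_l$. Then $W=2\sum_la_lg_lg_l^T$, so
\[
\|W\|_\F\le\|W\|_1\le2\sqrt S\,\|\rho\|,\qquad \|\diag W\|=2\|(G\circ G)a\|\lesssim\Lambda\sqrt S ,
\]
by Lemma \ref{lem:static}(b). Now \eqref{eq:m1} gives
\begin{equation}\label{eq:S1}
|\mathcal D(X)|\lesssim u^{-1}N^{-1/2}\big(\sqrt S\,\Lambda^{3/2}+\Lambda S\big)=u^2\sqrt S+uN^{-1/6}S .
\end{equation}

The quadratic part is $\R[\sum_l(\Delta_{ij})_{ll}^2]$. Here the constant in front of $S$ matters. By \eqref{eq:jump},
\[
(\Delta_{ij})_{ll}^2\le CG_{li}^2G_{lj}^2+2(1+\eta)\gamma_{ij}^2\big(a_j^2G_{li}^4+a_i^2G_{lj}^4\big).
\]
The first term contributes $O(\|\rho\|^2/n)=O(u^3)$. With $\psi_i:=\sum_lG_{li}^4$, the second contributes
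\[
2(1+\eta)\sum_{i,j}P_{ij}\gamma_{ij}^2a_j^2\psi_i .
\]
We split the admissible pairs in this sum into two classes.

If $|G_{ij}|>\eta$, then $i,j\notin\Ex$ by (A2), and so $\gamma_{ij}^2a_j^2\lesssim G_{ij}^2$. For $i\notin\Ex$, we have $\rho_i\lesssim\Lambda$ and $\psi_i\lesssim\rho_i+\sum_{l\in\Ex}G_{li}^4$. By Lemma \ref{lem:static}(b), these pairs contribute at most
\[
\frac Cn\sum_{i\notin\Ex}\rho_i\psi_i\lesssim\frac{\|\rho\|^2+\Lambda^3}n\lesssim u^3 .
\]
If $|G_{ij}|\le\eta$, then $\gamma_{ij}\le t^2/(1-3\eta)$. Moreover $G_{li}^2\le(1+\eta)^2$ for $l,i\notin\Ex$. So Lemma \ref{lem:static}(b) gives, for large $N$,
\[
\bar\psi_b\le(1+\eta)^2\bar\rho_b+C\Lambda^2/n\le(1+3\eta)u .
\]
By \eqref{eq:convex} and \eqref{eq:eta}, these pairs contribute at most
\[
\frac{2(1+\eta)(1+3\eta)}{(1-3\eta)^2}\,t^2\cdot dt^2uS\le(2-\kappa)\,dt^2uS .
\]
Combine this with \eqref{eq:S1} and the inequality $Cu^2\sqrt S\le\frac\kappa8uS+C'u^3$. For large $N$, the drift of $S$ is at most
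\[
\beta_sS+Cu^3,\qquad \beta_s:=(2-\kappa)dt^2u_s+\kappa u_s/4 .
\]

Let $E_s=\exp\int_0^s\beta$. Treating $dt^2\ge1/2$ and $dt^2<1/2$ separately shows that $E_s/E_r\lesssim(u_s/u_r)^{2-\kappa/2}$ for $r\le s$. The stopped process $S_s/E_s-C\int_0^su_r^3E_r^{-1}dr$ is a supermartingale. Since $S\ge0$, optional stopping and \eqref{eq:int} give
\[
\p\Big(\sup_{r\le s\wedge\tau}S_r\ge y\Big)\le\frac{E_s}y\Big(S_0+C\int_0^s\frac{u_r^3}{E_r}\,dr\Big)\lesssim\frac{u_s^2}y .
\]
Thus, outside probability $O(N_1^{-1/4})$, we have $S<u^2N^{1/4}$ up to and including time $\tau$.

\medskip
On the intersection of these events, all four inequalities in \eqref{eq:regular} are strict at $\tau$. Right-continuity forces $\tau=1$. Then \eqref{eq:T} at $s=1$ is the assertion of the proposition. \qed

\subsection{Proof of Theorem \ref{thm:resolvent}}

From now on, $u,N,\Lambda$ are the functions of $t$ in \eqref{eq:uN}. By polarization, it suffices to treat one fixed unit vector $w\in\V$, since $\dim\V\le L$. Put
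\[
y(t)=K(t)^{-1}w,\qquad f(t)=w^Ty(t),\qquad \xi=n^{-1/3}N^{-1/24}.
\]

\medskip\noindent\emph{Step 1: one value of $t$.} Apply Proposition \ref{prop:trace} with $\lambda=0$ and with $\lambda=n^{1/3}/x$ for $x=1,\dots,6$. All seven conclusions hold with probability $1-O(N^{-1/4})$. The case $\lambda=0$ gives $G:=K(t)^{-1}\succ0$ and $\|G\|\lesssim\Lambda$.

Let $\delta=n^{1/3}(1-f)$. Positive definiteness of $K^\lambda$ means that $x+\delta>0$. By the Sherman--Morrison formula,
\[
(K^\lambda)^{-1}=G+\frac{n^{1/3}}{x+\delta}\,yy^T .
\]
Take the trace of the cube, subtract $\Tr G^3$, and divide by $nu^3$. This yields
\begin{equation}\label{eq:rational}
\frac{c_1}{x+\delta}+\frac{c_2}{(x+\delta)^2}+\frac{c_3}{(x+\delta)^3}=\frac1{x^3}+O(N^{-1/24}),\qquad x=1,\dots,6,
\end{equation}
where $c_1,c_2\ge0$ do not depend on $x$, and $c_3=(\|y\|^2/u)^3$.

The ratio of the left sides at $x=1$ and $x=2$ is at most $((2+\delta)/(1+\delta))^3$. By \eqref{eq:rational}, it is close to $8$. Hence $-1<\delta\le1$. Clearing denominators, the polynomial
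\[
x^3\big(c_1(x+\delta)^2+c_2(x+\delta)+c_3\big)-(x+\delta)^3
\]
is $O(N^{-1/24})$ at six fixed points. Its degree is at most five, so all its coefficients are $O(N^{-1/24})$. The coefficients of $x^5,x^4,x^3,x^2$ show in turn that $c_1$, $c_2$, $c_3-1$ and $\delta$ are $O(N^{-1/24})$. Therefore, with probability $1-O(N^{-1/4})$,
\begin{equation}\label{eq:point}
K(t)\succeq I/(C\Lambda),\qquad |f(t)-1|\lesssim\xi,\qquad \|y(t)\|^2=u\big(1+O(N^{-1/24})\big).
\end{equation}

\medskip\noindent\emph{Step 2: a grid.} We treat $t>0$; negative $t$ is handled in the same way. Start at $t=1/(2n)$, and pass from each point $t$ to $t(1+h)$, where
\[
h:=u^{-1}N^{-1/5}.
\]
Stop at the first point beyond the range in the theorem. Between consecutive points, $u$ changes by a factor $1+O(N^{-1/5})$. There are $O(n^{1/5}\log n)$ points with $u\le2$, and $O(N^{1/5})$ points in each later dyadic range of $u$. By a union bound, \eqref{eq:point} holds on the whole grid outside an event of probability
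\[
O\big(n^{-1/20}\log n+\omega_n^{-3/20}\big)=o(1).
\]
The spacing was chosen so that
\begin{equation}\label{eq:h}
h^2\Lambda=N^{-1/15},\qquad h^2u=n^{-1/3}N^{-1/15}\le\xi .
\end{equation}

\medskip\noindent\emph{Step 3: all values of $t$.} Let $t_0<t_1<t\le t_2$, where $t_0,t_1,t_2$ are consecutive grid points. Write $K_m,y_m,f_m$ for the values at $t_m$. Lemma \ref{lem:interp} gives
\[
K(t)=\theta_1K_1+\theta_2K_2+E,\qquad \theta_1,\theta_2\ge0,\qquad \|E\|+|\theta_1+\theta_2-1|\lesssim h^2 .
\]
By \eqref{eq:h}, this implies $K(t)\succeq I/(C\Lambda)$.

For any $K\succ0$ and any vector $v$, with $\|v\|_K^2:=v^TKv$,
\begin{equation}\label{eq:var}
2w^Tv-v^TKv=w^TK^{-1}w-\|v-K^{-1}w\|_K^2 .
\end{equation}
Applying this to $K_1$ and $K_2$, we get
\[
2w^Tv-v^TK(t)v\le\sum_{m=1,2}\theta_m\Big(f_m-\frac{\|v-y_m\|^2}{C\Lambda}\Big)+Ch^2(1+\|v\|^2).
\]
Now use $\|v\|^2\le2\|v-y_m\|^2+Cu$ and \eqref{eq:h}. The right side is at most $1+C\xi$. Maximizing over $v$ gives $f(t)\le1+C\xi$.

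Next apply Lemma \ref{lem:interp} to $t_0<t_1<t$. It gives $K_1=\theta_0'K_0+\theta'K(t)+E'$, with the same error bounds and with $\theta'\ge1/3$. Evaluate this at $y_1$. We have
\[
y_1^TK_1y_1=f_1,\qquad y_1^TK_0y_1\ge2f_1-f_0\ge1-C\xi,\qquad |y_1^TE'y_1|\lesssim h^2u\le\xi,
\]
where the middle inequality is from \eqref{eq:var}. It follows that $y_1^TK(t)y_1\le1+C\xi$. Using \eqref{eq:var} once more,
\[
0\le\|y_1-y(t)\|_{K(t)}^2=f(t)-2f_1+y_1^TK(t)y_1\le f(t)-1+C\xi\lesssim\xi .
\]
Thus $|f(t)-1|\lesssim\xi$, and
\[
\|y(t)-y_1\|^2\lesssim\Lambda\xi=uN^{-1/24}.
\]
With \eqref{eq:point} at $t_1$, this proves \eqref{eq:res}. \qed

\subsection{Proofs of Theorem \ref{thm:spectrum} and Theorem \ref{thm:intro}(i)}

For $|r|\ge n$, the matrix $H(r)$ is strictly diagonally dominant and hence positive definite, so there is nothing to prove. For the other values, put $t=1/r$ and $G=K(t)^{-1}$, and work on the event of Theorem \ref{thm:resolvent}. All $o(\cdot)$ terms below are deterministic and uniform in $r$.

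As an operator on $\V$, the matrix $F:=\Pi G\Pi$ satisfies $\|F-I\|=o(n^{-1/3})$. By \eqref{eq:K}, $H(r)$ is congruent to $I-tG^{1/2}PG^{1/2}$. The nonzero eigenvalues of $G^{1/2}PG^{1/2}$ are those of $F^{1/2}PF^{1/2}$ on $\V$. By Weyl's inequality, the eigenvalues of the latter operator are
\[
\mu_j(r)=\mu_j+o(n^{-1/3}).
\]
Thus $H(r)$ has $\#\{j:\mu_j(r)/r>1\}$ negative eigenvalues, and it is singular exactly when $r=\mu_j(r)$ for some $j$. This proves (a). Part (b) follows from the intermediate value theorem, since $\mu_j(r)$ is continuous in $r$.

If $H(r)x=0$ and $x\neq0$, then $x=Gw$, where $w=tPx\in\V$ is nonzero. Rescale $x$ so that $\|w\|=1$. Then
\[
\|x\|^2=(1+o(1))u,\qquad \Pi x=Fw=w+o(n^{-1/3}),\qquad (P-rI)\Pi x=r(w-Fw).
\]
Here $r$ is bounded by (a), and $1/u=1-d/r^2$. This proves (c).

For Theorem \ref{thm:intro}(i), condition on $\sigma$. The matrix $P$ has eigenvalue $d=n(p+q)/2$ on $\mathbf 1$, and eigenvalue $\mu=n(p-q)/2$ on $\sigma$. We have $\mu^2/d=1+\eps$ and $d-|\mu|\ge1/L$. These imply $d\ge1+1/L$, so \eqref{eq:assume} holds.

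Choose $\omega_n\to\infty$ with $|\mu|\ge\sqrt d+2\omega_nn^{-1/3}$. Since $\bar d=d+O_\p(n^{-1/2})$, the algorithm discards the zeros near $d$ and keeps those near $\mu$. By (a) and (b), $\hat r=\mu+o(n^{-1/3})$ with probability $1-o(1)$. By (c) and the gap between $d$ and $\mu$, the component of $\Pi\hat x$ along $\mathbf 1$ is $o(\|\Pi\hat x\|)$. Hence
\[
\frac1n\langle\hat x,\sigma\rangle^2=(1+o(1))\Big(1-\frac d{\hat r^2}\Big)=(1+o(1))\frac\eps{1+\eps},
\]
where the last step uses $\eps\gg n^{-1/3}$. \qed

\appendix

\section{Proof of Theorem \ref{thm:lower}}\label{app:lower}

Any randomness of the estimator can be fixed by conditioning. Put
\[
\delta=(\log n/n)^{1/3},\qquad J=\lceil1/\delta\rceil .
\]

\medskip\noindent\emph{Revealing a few labels.} Reveal the labels of $J$ independent uniform nodes $i_1,\dots,i_J$. Let $\mathcal G$ be the information consisting of $A$, these nodes and their labels. Given $(A,\sigma)$, the statistic $\frac nJ\sum_l\tilde x_{i_l}\sigma_{i_l}$ is unbiased for $\langle\tilde x,\sigma\rangle$, with variance at most $n/J$. So $\E\Var(\langle\tilde x,\sigma\rangle\mid\mathcal G)\le n/J$. By Cauchy--Schwarz,
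\begin{equation}\label{eq:pin}
\frac1n\E\langle\tilde x,\sigma\rangle^2\le\Psi(\mathcal G)+\delta,\qquad\text{where }\ \Psi(\mathcal G):=\frac1n\sum_l\E\big(\E[\sigma_l\mid\mathcal G]^2\big).
\end{equation}

\medskip\noindent\emph{A symmetric observation.} Let $i_+$ and $i_-$ be revealed nodes with labels $+1$ and $-1$. For another node $j$, consider $Y_j=(A_{i_+j},A_{i_-j})$. Whatever $\sigma_j$ is, the two entries differ with probability $\pi_0=p+q-2pq$. If they agree, they carry no information. If they differ, their difference is $\sigma_j$ times an independent sign of mean $\vartheta=(p-q)/\pi_0$.

For a sign of mean $m$, such a noisy copy explains the variance
\[
\frac{\vartheta^2(1-m^2)^2}{1-\vartheta^2m^2}\le\vartheta^2(1-m^2).
\]
Let $\mathcal G'$ be any information such that $Y_j$ is independent of $(\mathcal G',\sigma)$ given $\sigma_j$. Given $\mathcal G'$, the quantity $\E[\sigma_l\mid\mathcal G',\sigma_j]$ is affine in $\sigma_j$. Therefore, for any $\pi\in[\pi_0\vartheta^2,1]$,
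\begin{equation}\label{eq:erase}
\Psi(\mathcal G',Y_j)\le(1-\pi)\Psi(\mathcal G')+\pi\Psi(\mathcal G',\sigma_j).
\end{equation}
Since $n\pi_0\vartheta^2/2=1+\eps+O(1/n)$, we can take $\pi=2(1+\eps')/n$, with $\eps'=\max\{\eps,0\}+C/n$.

\medskip\noindent\emph{The exploration.} Each node is unrevealed, active or retired. Initially $i_1,\dots,i_J$ are active. At every stage, the information consists of the history of the exploration and the entries $A_{ij}$ with an unrevealed endpoint and no retired endpoint. Entries between revealed nodes are irrelevant once their labels are known. One step has three parts.
\begin{enumerate}
\item For each label that has no active node, reveal and activate a uniformly chosen unrevealed node with that label.
\item Retire one active node of each label.
\item Reveal and activate each unrevealed node independently with probability $\pi$.
\end{enumerate}
The exploration never consults the graph. Part 1 adds information. Parts 2 and 3 replace the observations $Y_j$ by randomly revealed labels. Applying \eqref{eq:erase} to one $j$ at a time, conditionally on the history, shows that $\Psi$ does not decrease.

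Let $\delta'=\eps'+\delta$ and $m_1=\lceil n\delta'\rceil$. We may assume $m_1<n/2$, because otherwise the claimed bound exceeds one. Run $m_1$ steps, and then continue until no node is active. Let $\tau\le n/2$ be the total number of steps.

At the end, $\tau$ nodes of each label are retired. Given the history, the remaining labels form a uniform balanced partition, and only the graph among the remaining nodes is observed. By symmetry under a global sign change, each remaining label has conditional mean zero. Hence
\begin{equation}\label{eq:tau}
\Psi(\mathcal G)\le2\E\tau/n .
\end{equation}

\medskip\noindent\emph{Its duration.} Let $Q_m^\pm$ count the active nodes of each label after $m$ steps. We can couple the exploration with independent variables $B_m^\pm\sim{\rm Binomial}(n/2-m,\pi)$ so that
\[
Q_{m+1}^\pm\le(Q_m^\pm-1)_++B_m^\pm,\qquad \E B^\pm_m\le1+\eps'-2m/n .
\]
Unrolling the recursion,
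\[
Q_{m_1}^\pm\le J+\max_{0\le m'\le m_1}\sum_{m=m'}^{m_1-1}(B_m^\pm-1).
\]
Each of these sums has nonpositive mean, because $m_1-1\ge n\eps'$. Doob's inequality gives $\E Q_{m_1}^\pm\lesssim J+\sqrt{n\delta'}$.

For $m\ge m_1$, the $B_m^\pm$ are dominated by i.i.d.\ binomial variables of mean $1-\delta'$. Lemma \ref{lem:queue} below then gives
\[
\E\tau\le m_1+C\Big(\frac{\log n}{\delta'^2}+\frac{J+\sqrt{n\delta'}}{\delta'}\Big)\le n\eps'+Cn\delta ,
\]
where we used $\delta'\ge\delta$ and $n\delta^3=\log n$. Together with \eqref{eq:pin} and \eqref{eq:tau}, this proves the theorem. \qed

\begin{lemma}\label{lem:queue}
Let $Q_{m+1}=(Q_m-1)_++B_m$, where the $B_m$ are i.i.d.\ nonnegative integers with mean $1-\delta\in(0,1)$ and variance at most one. Start two independent copies at $x_1$ and $x_2$, and let $\tau_0$ be the first time both are zero. Then
\[
\E\tau_0\lesssim\delta^{-2}\log(2/\delta)+(x_1+x_2)/\delta .
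\]
\end{lemma}

\begin{proof}
Write $p_m(x)=\p_x(Q_m=0)$ and $p_m=p_m(0)$. The recursion gives
\[
\E_xQ_{m+1}-\E_xQ_m=p_m(x)-\delta .
\]
The chain is monotone in its starting point, and it is stochastically increasing in $m$ when started at zero. Consequently, $p_m$ is nonincreasing, and
\[
p_m\ge\delta,\qquad p_m\ge p_m(x),\qquad \sum_m(p_m-p_m(x))\le x .
\]
Unrolling the recursion and using Doob's inequality,
\[
(m+1)(p_m-\delta)\le\E_0Q_{m+1}\le3\sqrt{m+1}.
\]
By the strong Markov property at $\tau_0$, for every $M$,
\[
\sum_{m<M}\big(p_m^2-p_m(x_1)p_m(x_2)\big)=\E\sum_{(M-\tau_0)_+\le m<M}p_m^2\ge\delta^2\,\E\min\{\tau_0,M\}.
\]
On the left, the terms with $m\le\delta^{-2}$ sum to $O(\log(2/\delta))$. For larger $m$ we have $p_m\le4\delta$, so the $m$th term is at most $4\delta(2p_m-p_m(x_1)-p_m(x_2))$. These terms sum to at most $4\delta(x_1+x_2)$. Let $M\to\infty$.
\end{proof}

\section{Auxiliary Lemmas}\label{app:aux}

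\begin{lemma}\label{lem:update}
Let $G\succ0$, $i\neq j$ and $0<|t|<1$. If $\mathsf d_{ij}>0$, then $G^{-1}+M_{ij}\succ0$, and its inverse is $G+\Delta_{ij}$ with $\Delta_{ij}$ as in \eqref{eq:jump}.
\end{lemma}

\begin{proof}
Write $M_{ij}=UMU^T$, where $U=(e_i,e_j)$ and $M$ is $2\times2$. Then $\det M=-t^2/(1-t^2)$, and
\[
M^{-1}=-\begin{pmatrix}1&1/t\\1/t&1\end{pmatrix},\qquad
M^{-1}+U^TGU=\begin{pmatrix}a_i&G_{ij}-1/t\\G_{ij}-1/t&a_j\end{pmatrix}.
\]
The last matrix has determinant $-\mathsf d_{ij}/t^2$, and the Woodbury identity gives \eqref{eq:jump}. Moreover,
\[
\det(G^{-1}+M_{ij})\det G=\mathsf d_{ij}/(1-t^2)>0 .
\]
Since $M_{ij}$ has only one negative eigenvalue, $G^{-1}+M_{ij}$ has at most one nonpositive eigenvalue. Its determinant is positive, so it has none.
\end{proof}

\begin{lemma}\label{lem:interp}
Let $t_1\ne t_2$ have the same sign, with $|t_1|\le|t|\le|t_2|\le d^{-1/2}$ and $t$ between them. Suppose $t_2/t_1-1\lesssim h\le1$. Put $\varphi(t)=t/(1-t^2)$ and
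\[
\theta_1=\frac{\varphi(t)}{\varphi(t_1)}\,\frac{t_2-t}{t_2-t_1},\qquad \theta_2=\frac{\varphi(t)}{\varphi(t_2)}\,\frac{t-t_1}{t_2-t_1}.
\]
Then, for every multigraph, $K(t)=\theta_1K(t_1)+\theta_2K(t_2)+E$, with $\|E\|+|\theta_1+\theta_2-1|\lesssim h^2$.
\end{lemma}

\begin{proof}
We have
\[
K(t)/\varphi(t)=tD-A+(t^{-1}-t)I+(1-t^2)P .
\]
Linear interpolation in $t$ is exact on $tD-A$. The coefficients of $I$ and $P$ have second derivatives $O(|t|^{-3})$, so their interpolation errors are $O(h^2/|t|)$. Multiply by $\varphi(t)=O(|t|)$ and use $\|P\|\le L$. The coefficient of $I$ in $E$ is $1-\theta_1-\theta_2$.
\end{proof}

\end{document}
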